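# Conformal welding of mismatched and critical multiplicative chaos

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two Gaussian multiplicative chaos measures on the circle, with any parameters $\gamma_1,\gamma_2\in[0,2]$ not both equal to the critical value $2$, can almost surely be conformally welded. The welding is unique, and the curve is Hölder continuous when parametrised by quantum length. The measures need not be independent, and the result holds for all rotations simultaneously. This settles the full-range problem of Kupiainen, McAuley and Saksman and the critical case of the problem of Astala, Jones, Kupiainen and Saksman.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$, and let $X$ be the Gaussian field with covariance $-\ln|e^{2\pi ix}-e^{2\pi iy}|$. For $\gamma\in[0,2]$, let $\mu^\gamma$ be the multiplicative chaos of $\gamma X/\sqrt2$. It is the boundary length measure of $\gamma$-Liouville quantum gravity. Thus $\mu^0$ is Lebesgue measure and $\mu^2$ is the critical chaos.

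Given finite nonatomic measures $\mu_1,\mu_2$ of full support, and $\theta_1,\theta_2\in\mathbb T$, set
$$\varphi_j(x)=\theta_j+\mu_j([0,x])/\mu_j(\mathbb T).$$
A *welding* consists of a continuous injection $F:\mathbb T\to\mathbb C$ and conformal maps $f_1,f_2$, from the unit disc and its exterior onto the two sides of $F(\mathbb T)$, such that
$$f_j(e^{2\pi ix})=F(\varphi_j(x)),\qquad j=1,2.$$

### Previous results

- Astala, Jones, Kupiainen and Saksman [1] solved the case $\gamma_1<2$, $\gamma_2=0$ and left the critical case open. Their two-measure theorem concerns $\varphi_1\circ\varphi_2^{-1}$, which does not match lengths. Tecu [17] treated a parameter that increases slowly to criticality with the scale, but not the critical chaos.
- For independent quantum wedges with $\gamma_1=\gamma_2<2$, the welding curve is SLE, by the quantum zipper of Sheffield [16] and Duplantier–Sheffield [7]. See Fan–Sung [8] for the circle with a uniform rotation. For independent wedges with $\gamma_1=\gamma_2=2$, existence is due to Holden–Powell [9] and removability to Kavvadias–Miller–Schoug [11].
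- For unequal nonzero parameters, Kupiainen, McAuley and Saksman [12] treated independent measures, with arbitrary rotations, when both parameters are below a small unspecified constant. They raised the problem of covering the whole subcritical range. Binder and Kojar [4] treated independent measures with parameters below $0.1818$ in their normalisation.

### The new result

**Theorem 1.** For each $\gamma\in[0,2]$ there is a class $\mathcal G_\gamma$ of measures, containing $\mu^\gamma$ almost surely, with the following property. Let $(\gamma_1,\gamma_2)\ne(2,2)$. For **all** $\mu_1\in\mathcal G_{\gamma_1}$, $\mu_2\in\mathcal G_{\gamma_2}$ and $\theta_1,\theta_2\in\mathbb T$:

1. a welding exists, and $F$ is Hölder continuous;
2. $f_j$ is Hölder continuous up to the circle whenever $\gamma_j<2$;
3. the curve is conformally removable, so the welding is unique up to Möbius maps.

In particular, the conclusion holds almost surely under every coupling of $\mu^{\gamma_1}$ and $\mu^{\gamma_2}$. What is new is the full subcritical range, the welding of critical chaos to any subcritical chaos or to Lebesgue measure, and the removal of independence. We make no claim when both measures are critical.

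### The idea

From [7] we take the idea of gluing by quantum length. We control the result with exponential martingales whose exponents, like those in [7], obey the boundary KPZ relation
$$\hat d=\beta Q-\beta^2,\qquad Q=\gamma/2+2/\gamma.$$
No SLE coupling is available here, so we run the martingales along trees of intervals. The equation $\hat d=1$ has the two dual roots $\gamma/2$ and $2/\gamma$. The gap between them drives the proof.

The obstacles to welding are bottlenecks: places that are far apart in quantum length but conformally close in one disc. To surround a point, one must also surround its bottleneck partners in the first disc, their partners in the second disc, and so on. We show that passing to partners in disc $j$ multiplies the total number of scales involved by at most $\alpha_j$. Here $\alpha_j<1$ if $\gamma_j<2$, and $\alpha_j$ is arbitrarily close to $1$ if $\gamma_j=2$. Since $\alpha_1\alpha_2<1$, the process closes up at linear cost.

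The passage from modulus bounds to a welding follows the general strategy of Lehto and [1]. The change of measure and the ballot estimate are standard tools from branching random walks.

**Notation.** We write $\log=\log_2$, $d$ for distance on $\mathbb T$, $|A|$ for length, and $cA$ for the concentric dilate of an arc. Dyadic arcs are half-open. Those in the domain of $\varphi_j$ are called *intervals*. Their grid is shifted by a parameter $\sigma\in\mathbb T$, and an interval $I$ has *generation* $n(I)=\log(1/|I|)$. Dyadic arcs of the target, the *length circle*, are called *cells*. Any arc $J$ of the length circle has *level* $k(J)=\log(1/|J|)$.

## 2. The chaos

Put $\rho=\gamma^2/4$. Fix a smooth, even, nonnegative, positive definite function $\Phi$ supported in $[-1/4,1/4]$, with $\Phi(0)=1$. Let $Y_t(x)$ be Gaussian, with independent increments in $t$, mean $(1+\rho)t$, and
$$\operatorname{Cov}(Y_t(x),Y_t(y))=\frac{2\rho}{\ln2}\int_1^{2^t}\Phi(u\,d(x,y))\frac{du}{u}.$$
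Write $Y_{n+1}-Y_n=1+\rho-\xi_n$. The fields $\xi_n$ are smooth and independent, and $\xi_n$ has range of dependence at most $2^{-n-2}$. We have
$$2\,\mathbb E\,2^{-s(Y_{n+1}(x)-Y_n(x))}=2^{(s-1)(\rho s-1)}.\tag{1}$$
The right side is $2^{1-\hat d}$ for $\beta=s\gamma/2$.

Let $\mu_{(n)}$ be the limit of $2^{t-n-Y_t+Y_n}dx$ as $t\to\infty$, with an extra factor $\sqrt t$ when $\gamma=2$. Then
$$\mu:=\mu_{(0)}=2^{n-Y_n}\mu_{(n)}.$$
Set $Z_I=\mu_{(n(I))}(I)/|I|$. For $n(I)\ge4$, the rescaled restriction of $\mu_{(n(I))}$ to $3I$ has a law that does not depend on $I$.

We use the following standard facts [5, 6, 13, 14].

**(F1)** The measures $\mu_{(n)}$ are finite, nonatomic and of full support. Also $\mathbb EZ_I^s<\infty$ for every real $s<1$. If $\gamma<2$, then $x\mapsto\mu([0,x])$ is Hölder continuous.

**(F2)** If $\gamma=2$, then $\inf_{t,x}Y_t(x)>-\infty$ almost surely. For $b>0$, the measures
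$$m_n(dx)=(b+Y_n(x))\mathbf 1_{\{\min_{t\le n}Y_t(x)>-b\}}2^{n-Y_n(x)}dx$$
have martingale densities. On $\{\inf Y>-b\}$, their limit is a constant multiple of $\mu$.

**(F3)** Up to constants, the chaos does not depend on the choice of standard regularisation. Adding a smooth Gaussian field multiplies it by a positive continuous function.

For $r\ne0$, the $r$-th Fourier coefficient of $\int_1^\infty\Phi(u\,d(x,0))\,du/u$ is
$$\frac1{2|r|}-\frac1{|r|}\int_{|r|}^\infty\widehat\Phi.$$
The corresponding coefficient for $X$ is $1/(2|r|)$. The difference is nonnegative and rapidly decreasing. By (F3), we can therefore couple $\mu^\gamma$ and $\mu$ so that they are *comparable*, meaning that each is bounded by a constant times the other.

The next lemma is closely related to the capacity results of [15].

**Lemma 2.** Almost surely, $\int\log(1/d(x,y))\,\mu(dy)<\infty$ for $\mu$-almost every $x$.

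*Proof.* Use $m_n$ from (F2) if $\gamma=2$, and $m_n=2^{n-Y_n}dx$ otherwise. Let $m_\infty$ be the limit. Weighting by $2^{n-Y_n(x)}$ turns $Y_t(x)$ into a Brownian motion with drift $1-\rho$. Fatou's lemma, with the reflection principle when $\rho=1$, gives
$$\mathbb E\,m_\infty\{Y_n<5\log n\}\le Cn^{-3/2}\log^3n .$$
So for $m_\infty$-almost every $x$, we have $Y_n(x)>4\log n$ for all large $n$.

On $\{Y_n>4\log n\}$, the density of $m_n$ is at most $C2^nn^{-3}$. Increments after time $n$ are independent at distances exceeding $2^{-n}$. Conditional Fatou therefore gives
$$\mathbb E\,m_\infty^{\otimes2}\{(x,y):Y_n(x)>4\log n,\ 2^{-n}<d(x,y)<2^{2-n}\}\le Cn^{-3}.$$
Multiply by $n$ and sum. When $\gamma=2$, let $b\to\infty$. Since $\mu$ has no atoms, the lemma follows. ∎

For $x\in I$ and $n=n(I)\ge4$, define
$$R_I(x)=2^n\int\log^+\frac{|I|}{d(x,y)}\,\mu_{(n)}(dy).$$
By Lemma 2 and dominated convergence, there are $M_i\uparrow\infty$ with
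$$\mathbb E\big(2^n\mu_{(n)}\{x\in I:R_I(x)>M_i\}\big)^{15/16}\le2^{-i}.$$
Put $\Theta=1+\sum_i\mathbf1_{(M_i,\infty)}$. Then $\Theta\uparrow\infty$, and
$$\widetilde Z_I:=2^n\int_I\Theta(R_I)\,d\mu_{(n)}\quad\text{satisfies}\quad\mathbb E\widetilde Z_I^{15/16}\le C.\tag{2}$$

We collect all local errors in one quantity. For any interval $I$, with $n=n(I)$, put
$$r(I)=\sup\{|Y_{n'}(x)-Y_n(y)|:x,y\in3I,\ n'=n,\dots,n+3\},$$
$$\operatorname{err}(I)=r(I)+\sum_{I'\subset3I,\ |I'|=|I|/8}\log^+(1/Z_{I'}).$$

**Lemma 3.** For every $\lambda>0$ and every finite family $V$ of intervals,
$$\mathbb E\,2^{\lambda\sum_{I\in V}\operatorname{err}(I)}\le C_\lambda^{|V|}.$$
This remains true if finitely many $\xi_n$ are shifted by deterministic functions $h_n\ge0$ with $h_n+2^{-n}|h_n'|$ bounded by a fixed constant.

*Proof.* For an interval $J$ of generation $n$, put
$$\zeta_J=1+\sum_{i=0}^2\sup_{3J}|\xi_{n+i}|+|J|\sup_{3J}|\xi_n'|.$$
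Our bounds will be increasing in the $\zeta$'s and decreasing in the $Z$'s. A shift raises each $\zeta_J$ by at most a constant and only increases the $Z$'s, so we may ignore it.

By scaling and Gaussian concentration, the $\zeta_J$ are uniformly sub-Gaussian. They split into boundedly many independent families. Hölder's inequality gives, for $t_J\ge0$,
$$\mathbb E\exp\Big(\sum t_J\zeta_J\Big)\le\exp\Big(C\sum(t_J+t_J^2)\Big).\tag{3}$$

*The terms $r(I)$.* We have $r(I)\le C\sum_{J\supseteq I}(|I|/|J|)\zeta_J$. Thus $\sum_Vr(I)\le C\sum_Jg(J)\zeta_J$, where $g=\sum_{i\ge0}g_i$ and
$$g_i(J)=2^{-i}\#\{I\in V:I\subset J,\ |I|=2^{-i}|J|\}.$$
Since $g_i\le1$ and $\|g_i\|_1\le2^{-i}|V|$, we have $\|g\|_1+\|g\|_2^2\le C|V|$. Now apply (3).

*The terms $z(I)=\log^+(1/Z_I)$.* Let $\mathcal F$ be any family of $s$ intervals. Let $\mathcal B$ consist of these intervals and their ancestors. Let $\mathcal W$ consist of the children of members of $\mathcal B$ that are not in $\mathcal B$. Then $\mathcal W$ partitions the circle.

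If $J',J''$ are the children of $J$, then $z(J)\le\zeta_J+(z(J')+z(J''))/2$. Iterating,
$$\sum_{\mathcal F}z(I)\le\sum_{\mathcal B}f(J)\zeta_J+\sum_{\mathcal W}f(W)z(W),\qquad f(J)=\sum_{I\in\mathcal F,\ I\supseteq J}\frac{|J|}{|I|}\le2 .$$
Here $\sum_{\mathcal W}f=s$. Fewer than $s$ members of $\mathcal B$ have both children in $\mathcal B$. Every other member $J$ has a child $W\in\mathcal W$ with $f(W)=f(J)/2$. Hence $\sum_{\mathcal B}f\le4s$, and (3) handles the first sum.

The variables $z(W)$ for pairwise nonadjacent $W$ are independent, so they split into three independent families. By (F1) and convexity, $\mathbb Ee^{tz(W)}\le e^{Ct}$ for bounded $t\ge0$. Hölder's inequality completes the proof. ∎

## 3. A first-moment bound over all trees

Fix $\sigma$ and a finite set $P\subset\mathbb T$ with at least two points. Call an interval $I$ *isolated* if $9I$ contains at most one point of $P$. The *tree of $P$* consists of the root $\mathbb T$ and all intervals that meet $P$ and have a non-isolated parent. Its leaves are its isolated nodes, and each contains one point.

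If $I'$ is a leaf and $I$ is a node with $|I|<|I'|$, then $I$ lies outside $9I'$, so $9I$ misses $I'$. Consequently:
$$\text{moving the points inside their leaves does not change the tree.}\tag{4}$$

Call a node $I$ *crowded* if $9I\setminus I$ meets $P$. Call it *special* if it is the root, a leaf, a branching node or crowded. The parent of a leaf or of a crowded node is branching or crowded. Hence:
$$\text{each non-root special node is joined through special ancestors to a branching node.}\tag{5}$$

The other nodes form maximal paths, called *chains*. A *skeleton* is a tree with one distinguished node in each chain. Its vertex set $V$ consists of the special nodes and the first, last and distinguished nodes of each chain. Edges join successive vertices. An edge is *long* if it lies within a chain, and *short* otherwise. A short edge joins a parent to a child.

Give a vertex $I$ the *height* $Y(I)=Y_{n(I)}(x)$. Here $x$ is the centre of $I$ if $I$ is special. If $I$ lies in a chain $c$, then $x$ is the centre $x_c$ of the last node of $c$. A skeleton is *admissible* if each distinguished node minimises $Y_n(x_c)$ along its chain.

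For an edge $e$, let $\tau_e\ge1$ be its length in generations, and let $\Delta_e$ be its height increment away from the root. Put $\mathrm{Err}=\sum_V\operatorname{err}(I)$. Then
$$\sum_{e\text{ short}}|\Delta_e|\le2\,\mathrm{Err}.\tag{6}$$

Fix a rational $\varepsilon\in(0,1/4]$, with $\rho(1+5\varepsilon/2)<1$ if $\gamma<2$. Set
$$p'=1+\varepsilon,\qquad p=\begin{cases}1+2\varepsilon,&\gamma<2,\\1-\varepsilon,&\gamma=2.\end{cases}\tag{7}$$
For $\lambda>0$, the *score* of a skeleton is
$$S=\sum_e\Big(p\Delta_e^--p'\Delta_e^++\tfrac1{10}\log\tau_e\Big)+\tfrac34\sum_{I\text{ leaf}}\log\widetilde Z_I+\lambda\,\mathrm{Err}.$$

**Proposition 4.** There is $C=C(\gamma,\varepsilon,\lambda)$ such that, almost surely,
$$\int_{\mathbb T}\ \sum_{\text{admissible skeletons}}2^{S-C|V|}\,d\sigma<\infty .$$

*Proof.* Fix $\sigma$ and a skeleton. By (6), we may drop the short edges from $S$ after increasing $\lambda$. Products over $e$ below run over long edges.

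The increments $\xi_n(x_c)$ used by long edges are independent, because chain nodes are not crowded. For a leaf $I$, the variable $\widetilde Z_I$ depends only on the $\xi_n|_{3I}$ with $n\ge n(I)$. All other nodes of those generations lie outside $9I$. So the $\widetilde Z_I$ are independent of each other and of these increments.

By (1), $\prod_e2^{\tau_e-\Delta_e}$ is the density of a probability measure $\widetilde{\mathbb P}$. Under $\widetilde{\mathbb P}$, the independence just described and the laws of the $\widetilde Z_I$ are unchanged. Each $\xi_n$ is shifted by $\ln2\sum_c\operatorname{Cov}(\xi_n(\cdot),\xi_n(x_c))$, where the sum is over the chains using that layer. These $x_c$ are $2^{-n}$-separated, so Lemma 3 applies.

Let
$$H_e=2^{(p-1)\Delta_e^--(p'-1)\Delta_e^+}\,\mathbf1\{\text{the minimum of }Y_n(x_c)\text{ along }e\text{ is at an endpoint}\}.$$
Admissibility forces all these indicators to equal one. We claim that
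$$\widetilde{\mathbb E}H_e^{5/4}\le C\tau_e^{-3/2}.\tag{8}$$

If $\gamma<2$, then $H_e^{5/4}\le2^{-5\varepsilon\Delta_e/4}+2^{-5\varepsilon\Delta_e/2}$. By (1),
$$\widetilde{\mathbb E}\,2^{-t\Delta_e}=2^{\tau_et(\rho(1+t)-1)},$$
so both terms decay exponentially.

If $\gamma=2$, the heights form a centred Gaussian random walk $(B_i)$ under $\widetilde{\mathbb P}$, and the exponential factor is $2^{-\varepsilon|\Delta_e|}$. Apply to the walk and its time reversal the ballot estimate (see [2])
$$\mathbb P\big(\min_{i\le\tau}B_i\ge0,\ B_\tau\in[s,s+1]\big)\le C(1+s)\tau^{-3/2}\qquad(B_0=0,\ s\ge0).$$
This proves (8).

Now use Hölder's inequality with exponents $5/4$ and $5$, together with (2), (8) and Lemma 3:
$$\mathbb E[2^S;\text{admissible}]\le\prod_e2^{-\tau_e}\tau_e^{1/10}\ \widetilde{\mathbb E}\Big[\prod_eH_e\prod_I\widetilde Z_I^{3/4}\cdot2^{\lambda\mathrm{Err}}\Big]\le C^{|V|}\prod_e2^{-\tau_e}\tau_e^{-11/10}.$$
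A skeleton with $s$ vertices is specified by one of at most $C^s$ labelled shapes, the lengths $\tau_e$, and at most $2^{\tau_e}$ choices along each long edge. Since $\sum\tau^{-11/10}<\infty$, the total over these skeletons is at most $C^s$, uniformly in $\sigma$. The proposition follows. ∎

Fix a probability-one event on which the almost sure statements of (F1) hold and Proposition 4 holds for all allowed $\varepsilon$ and all integers $\lambda$. **Define $\mathcal G_\gamma$ to be the class of measures comparable to a realisation of $\mu$ from this event.**

From now on the field is fixed. Constants $C$ may depend on the realisation, the comparison constants and $\varepsilon$. Constants $C_*$ are absolute.

## 4. Partitions of the length circle

Fix a probability measure $\nu\in\mathcal G_\gamma$. Let $\varphi(x)=\theta+\nu([0,x])$ and $\psi=\varphi^{-1}$. For arcs $A,A'$ of the length circle, put
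$$\Lambda(A,A')=\int_{\psi A}\int_{\psi A'}\frac{dx\,dy}{d(x,y)^2}.$$
Call $A,A'$ *linked* if $d(\psi A,\psi A')\le\min(|\psi A|,|\psi A'|)$. An arc is linked to itself. Direct integration shows that
$$\Lambda(A,A')\le2\quad\text{if }A,A'\text{ are not linked.}\tag{9}$$

For an interval $I$, let $w(I)$ be the least $\nu$-mass of an interval $I'\subset3I$ with $|I'|=|I|/8$. For every vertex of a skeleton,
$$\log(1/w(I))\le Y(I)+\operatorname{err}(I)+C.\tag{10}$$

### Sampling a skeleton

Let $\Pi$ be a partition of the length circle into $m\ge2$ arcs. Choose two independent uniform points in each arc, and call their images under $\psi$ *samples*. Choose $\sigma$ uniformly and independently. We write $\mathbf E$ for expectation over these choices only.

Take the tree of the samples, and make it an admissible skeleton by distinguishing the first minimiser in each chain. Attach each sample $x$ to its leaf $I_x$ by a *terminal edge*. Give $x$ the height $k_x$, the level of its arc. Terminal edges are neither short nor long.

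We have
$$\mathbf E|V|\le Cm.\tag{11}$$
Indeed, it suffices to count crowded nodes. A crowded node of generation $n$ contains an endpoint of a gap between consecutive samples that has length $g\le5\cdot2^{-n}$ and contains a generation-$n$ grid point. Such a gap contains a grid point with probability at most $2^ng$. Summing over the allowed $n$ gives at most $10$ per gap.

### Counting level crossings

Fix a real $\ell$. A vertex or sample is *high* if its height exceeds $\ell$, and *low* otherwise. An arc is high if its level exceeds $\ell$. An edge is *crossing* if it has a high end and a low end. Oriented away from the root, a crossing edge is *rising* or *falling*. Let $e_\ell$ be the number of crossing edges, and put
$$G_\ell=p\,\#\{\text{falling nonterminal}\}+\tfrac34\#\{\text{falling terminal}\}-p'\,\#\{\text{rising}\}.$$

A crossing edge is *defective* if it is short, or if its low end is an interval $I$ with $w(I)\le8\cdot2^{-\ell}$. Let $\delta_\ell$ count the defective edges. By (6) and (10),
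$$\int_{\mathbb R}\delta_\ell\,d\ell\le C_*\mathrm{Err}+C|V|.\tag{12}$$

Two high samples form a *narrow pair* if they lie in $\psi A$ and $\psi A'$ for linked arcs $A,A'$ of length at most $8\cdot2^{-\ell}$. For $\ell\ge0$, define:

- $c_\ell$, the number of classes of high samples under the equivalence relation generated by narrow pairs;
- $n_\ell$, half the number of endpoints of $\Pi$ that separate a high arc from a low arc.

For $\ell<0$, put $c_\ell=n_\ell=0$. The samples in a run of consecutive high arcs belong to one class.

**Lemma 5.** For every $\ell$,
$$G_\ell\ge p\,n_\ell-(p+p')c_\ell-C_*\delta_\ell,\qquad G_\ell\ge\tfrac1{12}e_\ell-C_*(c_\ell+\delta_\ell).$$

*Proof.* For $\ell<0$ every crossing edge is defective, since samples are high and $w\le1$. So let $\ell\ge0$. The root is then low, and each component of the high part of the tree has exactly one rising edge. We consider three kinds of component.

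*Components containing samples.* We first show that every crossing edge on the path joining a narrow pair $x,x'$ is defective. Say $x\in B=\psi A$ and $x'\in B'=\psi A'$, with $|B|\ge|B'|$. Then $d(x,x')\le3|B|$.

Nodes on the path with $|I|>d(x,x')$ are crowded or branching, so their edges are short. If $|I|\le d(x,x')$, then $3I$ contains a subarc of $B$ or $B'$ of length $|I|/3$. This is clear if $x\in I$, or if $x'\in I$ and $|I|\le3|B'|$. In the remaining case it follows from $d(x',B)\le2|B'|<2|I|/3$. Hence $w(I)\le8\cdot2^{-\ell}$, as required.

A component containing samples therefore contains a whole class or has a defective boundary edge. So the number $u$ of such components satisfies $u\le c_\ell+\delta_\ell$.

Let these components have, in total, $v$ nonterminal and $t$ terminal falling edges. For each of the $2n_\ell$ consecutive high–low pairs of samples, take the first crossing edge on the path from the high sample. Any edge is chosen at most twice, since its descendant samples form a cyclic run. A falling terminal edge is chosen at most once, since its low sample is next to the other sample from the same arc. Thus $2n_\ell\le2u+2v+t$. As $p\le3/2$, these components contribute to $G_\ell$ at least
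$$p(v+t/2)-p'u\ge p\,n_\ell-(p+p')u.$$

*Components with a branching node but no sample.* Such a component has $y\ge2$ falling edges. It contributes at least $\frac34y-\frac54\ge(y+1)/12$.

*Components with neither.* Each has a short boundary edge. If it contains a special node, this follows from (5). Otherwise it lies in a chain. It must then contain an end of that chain, because the distinguished node has minimal height. So there are at most $\delta_\ell$ such components.

The first inequality follows. For the second, note that any component with $y$ falling edges contributes at least $(y+1)/12-4/3$. ∎

**Lemma 6.** For every sufficiently large $\lambda$,
$$\mathbf E\Big[\int G_\ell\,d\ell+\tfrac1{10}\sum_e\log\tau_e+\tfrac34\sum_x\log\Theta(R_{I_x}(x))+\lambda\,\mathrm{Err}\Big]\le C_\lambda m .$$

*Proof.* By Lemma 5, (11) and (12), the integrand is bounded below by an integrable variable.

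Given $\sigma$, let $\mathsf T$ be the skeleton together with the assignment of sample indices to leaves. By cyclic order, each skeleton has at most $2m\,2^m$ assignments of positive probability. By (4), the probability of $\mathsf T$ is $\prod_x\pi_x$, where
$$\pi_x=2^{k_x}\nu(I_x\cap\psi J_x)\le1$$
and $J_x$ is the arc of $x$. Jensen's inequality and Proposition 4 give
$$\mathbf E\Big[S-C|V|-\sum_x\log\pi_x\Big]\le\log\Big(2m\,2^m\int\sum2^{S-C|V|}d\sigma\Big)\le Cm.\tag{13}$$

Since $2^n\mu_{(n)}=2^{Y_n}\mu$, we have
$$\widetilde Z_{I_x}\ge C^{-1}2^{Y(I_x)-k_x-r(I_x)}\,\pi_x\,\mathbf E[\Theta(R_{I_x}(x))\mid\sigma,\mathsf T].$$
Insert this in (13). Discard the nonnegative terms $-\frac14\log\pi_x$, and apply conditional Jensen. Finally use (11) and
$$\sum_{e\text{ nonterminal}}(p\Delta_e^--p'\Delta_e^+)+\tfrac34\sum_x(Y(I_x)-k_x)\ge\int G_\ell\,d\ell .$$
The terms $r(I_x)$ are absorbed because $\lambda$ is arbitrary. ∎

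Let $\mathrm{Var}=\int e_\ell\,d\ell$. This is the sum of the absolute height differences over all edges, including terminal ones. Combine Lemmas 5 and 6 with (11) and (12), taking $\lambda$ larger than the absolute constants involved. We obtain
$$p\int n_\ell\,d\ell\le(p+p')\,\mathbf E\!\int c_\ell\,d\ell+Cm,\tag{14}$$
$$\mathbf E\Big[\mathrm{Var}+\mathrm{Err}+\sum_e\log(1+\tau_e)+\sum_x\log\Theta(R_{I_x}(x))\Big]\le C\Big(m+\mathbf E\!\int c_\ell\,d\ell\Big).\tag{15}$$

### The cost of bottlenecks

Consider a list of cells $K_1,\dots,K_m$, called *marks*, with levels $b_i\ge1$. Put $a_1=0$. For $i>1$, let $a_i$ be the largest integer $a\in[0,b_i]$ such that $K_i$ is within distance $2^{1-a}$ of an earlier mark of level at least $a$. The *gain* of $K_i$ is $b_i-a_i$. It counts the scales at which $K_i$ marks a new location.

**Proposition 7.** Let $\mathcal I$ be a set of indices $i$ such that $K_i$ is linked to $5K$ for some level-$b_i$ cell $K$ containing an earlier mark. Then
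$$\sum_{i\in\mathcal I}(b_i-a_i)\le\frac{p'}p\sum_{i\notin\mathcal I}(b_i-a_i)+Cm .$$

*Proof.* Let $\Pi$ be the partition cut out by the endpoints of the marks. It has at most $2m$ arcs. Call $K_i$ *active* at $\ell\ge0$ if $b_i>\ell$.

All arcs inside an active mark are high. Conversely, every high arc shares an endpoint with an active mark, because the endpoints of inactive marks lie on the grid of mesh $2^{-\lfloor\ell\rfloor}$. So each class of high samples contains all the samples of some active mark.

Take the earliest such mark $K_i$ in a class. If $a_i>\ell$, then $K_i$ and an earlier active mark lie in a common arc of length at most $4\cdot2^{-\ell}$, so their samples form narrow pairs. If $i\in\mathcal I$, its samples again form narrow pairs with those of an earlier active mark. Both cases contradict minimality. Hence
$$\int c_\ell\,d\ell\le\sum_{i\notin\mathcal I}(b_i-a_i).$$

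By (14), it remains to show that
$$\int n_\ell\,d\ell\ge\sum_i(b_i-a_i)-3m .$$
The first mark contributes at least $b_1-1$. Insert the others in order. Splitting an arc of level $k$ can lower $n_\ell$ only for $\ell\in[k,k+1]$, and then by at most one. Each mark causes at most two splits.

Now let $a_i+1<\ell<b_i$. The mark $K_i$ is at distance more than $2\cdot2^{-\ell}$ from all earlier active marks. It is therefore at distance more than $2^{-\ell}$ from all existing high arcs. It contains no earlier endpoint in its interior, so it lies in a single low arc. On each side of $K_i$, either the remainder of that arc is low, or the next existing arc is low. Inserting $K_i$ thus creates a new high run and changes no old one, so $n_\ell$ increases by one. This proves the claim. ∎

### Balanced partitions

Call $\Pi$ *balanced* if the lengths of adjacent arcs differ by a factor of at most $2$. Call $J\in\Pi$ *$M$-regular* if $|\psi J'|/|\psi J|\in[1/M,M]$ for both neighbours $J'$, and the set
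$$Q_J=\Big\{s\in J:\frac1{|J|}\int_J\log\frac{|\psi J|}{d(\psi s,\psi t)}\,dt\le M\Big\}$$
has measure at least $\frac34|J|$. For integers $\ell\ge0$, put
$$D_\ell=\max_A\sum_{J\in\Pi,\ J\not\subset A,\ k(J)\le\ell}\min(1,\Lambda(A,J)).$$
The maximum is over arcs $A$ that are unions of arcs of $\Pi$ and satisfy $|A|\le5\cdot2^{-\ell}$. An empty maximum is zero.

**Proposition 8.** The following hold uniformly over balanced partitions with $m$ arcs.

(i) For every $\eta>0$ there is $M$ such that at most $\eta m+C$ arcs are not $M$-regular.

(ii) For every $N$, we have $\sum_{\ell=0}^ND_\ell\le C(m+N)$.

*Proof.* Balance gives $\int n_\ell\,d\ell\le m/2$. For $\ell\ge0$ we have $c_\ell\le n_\ell$, unless all arcs are high, in which case $c_\ell=1$ and $\ell<\log m$. So the right side of (15) is at most $Cm$.

(i) Discard the boundedly many arcs near a point where the partition or the samples could leave a gap longer than $1/2$. That is, discard $J$ if the five arcs centred at $J$ have total $\psi$-length exceeding $1/2$.

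For a gap between consecutive samples, let $T$ be the sum of the $\tau_e$ along the path joining their leaves. Each edge lies on at most two such paths, so $\mathbf E\sum\log(1+T)\le Cm$. If the gap has length $g\le1/2$ and $x$ is either endpoint, then
$$|I_x|\le g\le2^T|I_x|.\tag{16}$$

Call a remaining arc $J$ *fine* if $\log(1+T)\le M_0$ for all gaps meeting the images of $J$ and its neighbours, and the first-chosen sample $x$ of $J$ satisfies
$$|Y(I_x)-k_x|+r(I_x)+\log\Theta(R_{I_x}(x))\le M_0 .$$
By (15), the expected number of remaining arcs that are not fine is at most $Cm/M_0$.

The length $|\psi J|$ lies between the gap separating its two samples and the sum of the three gaps meeting it. So if $J$ is fine, (16) makes $|I_x|$, $|\psi J|$ and the neighbouring image lengths comparable. Moreover, the average in the definition of $Q_J$, at $s=\varphi(x)$, is at most
$$\log^+(|\psi J|/|I_x|)+C2^{k_x-Y(I_x)+r(I_x)}R_{I_x}(x).$$
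This is bounded in terms of $M_0$. Hence, for a suitable $M=M(M_0)$, an arc that is not $M$-regular is fine with probability at most $3/4$. Taking $M_0$ large proves (i).

(ii) For each $\ell$, fix a maximising arc $A$. Bound $d^{-2}$ by the sum of the two kernels given by clockwise and anticlockwise distance. One of them gives at least $D_\ell/2$. By symmetry, we may lift to the line with $\psi A=[-\alpha,0]$ and use the kernel $(y-x)^{-2}$ for $y\in[0,1-\alpha]$.

Let $x_+$ be a sample from the arc immediately to the right of $A$. By balance, $\nu([-\alpha,x_+])\le15\cdot2^{-\ell}$. At the point $x_++y$, with $y>0$, the kernel integrated over $\psi A$ is at most $\min(1/y,\alpha/y^2)$. Therefore the low arcs $J$ with $\psi J\subset(x_+,x_++\alpha]$ satisfy
$$\sum_J\min\Big(1,\int_{\psi J-x_+}\frac{dy}y\Big)\ge D_\ell/2-3 .$$
Going from left to right, select one such arc, skip arcs until the skipped terms total at least $2$, and repeat. Take a sample $x_++y_i$ from each selected arc, and discard the last one. This leaves at least $D_\ell/8-C$ samples, with $y_{i+1}\ge4y_i$ and $4y_i\le\alpha$.

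Consider the interval containing $x_+$ whose length lies in $[2y_i,4y_i)$. It contains none of the later selected samples. With probability at least $1/2$ over $\sigma$, it contains $x_++y_i$. In that case call $i$ *successful*, and let $v_i$ be the smallest interval containing $x_+$ and $x_++y_i$.

The $v_i$ are distinct branching nodes on the path to $x_+$. The paths from $v_i$ to $x_++y_i$ are therefore edge-disjoint. Also $w(v_i)\le15\cdot2^{-\ell}$, since $|v_i|\le\alpha$.

If $Y(v_i)\ge\ell+1$, the corresponding path crosses every level in $(\ell,\ell+1)$. By (10), any given vertex $v$ satisfies both $Y(v)<\ell+1$ and $w(v)\le15\cdot2^{-\ell}$ for at most $\operatorname{err}(v)+C$ integers $\ell$. So the number of successes, summed over $\ell$, is at most $\mathrm{Var}+\mathrm{Err}+C|V|$. Take expectations and use (11) and (15). ∎

## 5. Test functions for both discs

Fix measures and rotations as in Theorem 1, and normalise the measures to have mass one. We add an index $j$ to the objects of Section 4. Define
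$$\mathcal E(v)=\iint\frac{(v(x)-v(y))^2}{d(x,y)^2}\,dx\,dy .$$
By Douglas's formula, $\mathcal E(v)$ is comparable to the Dirichlet energy of the harmonic extension of $v$ to either disc. A sequence of $[0,1]$-valued functions is *nested* if each equals $1$ wherever the next is positive.

**Proposition 9.** There is $C$ such that, for all large $N$ and every cell $K_1$ of level $N$, there are nested Lipschitz functions $u_1,\dots,u_h$ on the length circle, with $h\ge N/4$, such that:

- each $u_i$ equals $1$ on $K_1$;
- $\mathcal E(u_i\circ\varphi_j)\le C$ for $j=1,2$;
- the support of $u_1$ is covered by at most $C$ arcs of length $5\cdot2^{-N/2}$.

*Proof.* **Step 1: closing under links.** Since at least one parameter is subcritical, (7) lets us choose $\varepsilon_1,\varepsilon_2$ so that the ratios $\alpha_j=p_j'/p_j$ satisfy
$$\alpha_1\alpha_2<1 .$$

Fix a large integer $L$, and start a list of marks with $K_1$. Let $\mathcal T_b$ denote the set of level-$b$ cells that contain a mark. Suppose that, for some $b\le N$ and $K\in\mathcal T_b$, a level-$b$ cell $K'$ is linked to $5K$ on side $j$ and would have gain at least $L$ if appended. Then append it, and give it type $j$. Repeat until this is impossible. The process stops, since a cell already listed would have gain zero.

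Let $m$ be the final number of marks, and let $B_j$ be the total gain of type $j$. Proposition 7, applied on each side, gives
$$B_1\le\alpha_1(N+B_2)+Cm,\qquad B_2\le\alpha_2(N+B_1)+Cm .$$
Hence $B_1+B_2\le C'(N+m)$, with $C'$ independent of $L$. Also $m\le1+(B_1+B_2)/L$. Fixing $L\ge2C'$, we obtain $B_1+B_2+m\le CN$.

Let $U_\ell$ be the $2^{-\ell}$-neighbourhood of the marks of level at least $\ell$. Appending $K_i$ increases $|U_\ell|$ by at most $3\cdot2^{-\ell}$ for $a_i<\ell\le b_i$, and by at most $6\cdot2^{-a_i}$ for $\ell\le a_i$. Since the cells of $\mathcal T_\ell$ lie in $U_\ell$,
$$\sum_{\ell=0}^N\#\mathcal T_\ell\le\sum_{\ell=0}^N2^\ell|U_\ell|\le CN.\tag{17}$$

**Step 2: a balanced partition.** Subdivide a cell of level $\ell$ if it is within distance $2^{L+1-\ell}$ of a mark of level at least $\ell-L$. If a cell is subdivided, so are its parent and the parent's neighbours. The resulting partition $\Pi$ is therefore balanced. By (17), it has at most $CN$ cells.

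A level-$b$ cell linked on either side to $5K$, with $K\in\mathcal T_b$, would have gain less than $L$. It is therefore subdivided. In particular, $5K$ is a union of cells of $\Pi$ of level greater than $b$.

Let $K\in\mathcal T_\ell$, and let $J\in\Pi$ have level $b\le\ell$. If $\widehat K$ is the level-$b$ ancestor of $K$, then $5K\subset5\widehat K$, and $J$ is not linked to $5\widehat K$. By (9), $\Lambda_j(5K,J)\le2$. Thus
$$\sum_{J\in\Pi,\ k(J)\le\ell}\Lambda_j(5K,J)\le2D_{\ell,j}.\tag{18}$$

Define the *core* $\mathcal C_\ell=\bigcup_{K\in\mathcal T_\ell}3K$. Call a cell of $\Pi$ a *middle cell* for $\ell$ if its level lies in $[\ell+1,\ell+L+2]$.

Every cell of $\Pi$ outside the core is a middle cell or has level at most $\ell$. Otherwise its parent would lie outside the core, and hence at distance at least $2^{-\ell}$ from all marks of level at least $\ell$. But that parent was subdivided, so it is within $2^{-\ell-1}$ of such a mark.

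**Step 3: good levels.** Call an integer $\ell\in[N/2,N]$ *good* if:

- $\#\mathcal T_\ell$, $D_{\ell,1}$, $D_{\ell,2}$ and the number of middle cells are all at most $M$;
- every middle cell is $M$-regular on both sides.

A cell is a middle cell for at most $L+2$ values of $\ell$. By (17), Proposition 8 and Markov's inequality, we can fix $M$, independently of $N$ and $K_1$, so that at least $N/4$ levels are good when $N$ is large.

**Step 4: the functions.** For a good $\ell$, put $u=1$ on $\mathcal C_\ell$. At each endpoint of a component of the core, take the adjacent cell $J\in\Pi$ outside it. These are distinct middle cells contained in $\bigcup_{K\in\mathcal T_\ell}5K$.

Across each such $J$, let $u$ decrease from $1$ to $0$, with $|u'|$ equal to the normalised indicator of $Q_{J,1}\cap Q_{J,2}$. This set has measure at least $|J|/2$. Call this transition a *ramp*. Put $u=0$ elsewhere.

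The functions obtained are Lipschitz, are nested as $\ell$ increases, and have the required supports. It remains to bound $\mathcal E(u\circ\varphi_j)$.

Pairs with one point in the core and the other in a cell of level at most $\ell$ contribute at most $4M^2$, by (18). Every other contributing pair has a point in a middle cell $J$, and there are at most $M$ such cells.

Let $\Omega$ be the image under $\psi_j$ of $J$ and its two neighbours. For large $N$, it has length less than $1/2$. By regularity, $\psi_jJ\times\Omega^c$ contributes at most $2M$.

On $\Omega$, the function $u\circ\varphi_j$ is a constant plus at most three signed ramps. Suppose a ramp has derivative given by the probability measure $\omega$. Writing its squared increments as double integrals against $\omega$, and applying Fubini, bounds its energy on $\Omega^2$ by
$$2\iint\ln\frac{|\Omega|}{d(x,y)}\,\omega(dx)\,\omega(dy).$$
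This is at most $C(M)$. Indeed, $|\Omega|$ is comparable to the image length of the ramp cell $J'$, while $(\varphi_j)_*\omega$ is supported on $Q_{J',j}$ and has density at most $2/|J'|$. ∎

## 6. Proof of Theorem 1

Let $\mathsf Pv$ denote the harmonic extension of $v$. Put $\chi(t)=\min(1,(3t-1)^+)$.

**Lemma 10.** If $v_1,\dots,v_h$ are nested and $\mathcal E(v_i)\le M$, then $h^{-1}\sum_i\chi(\mathsf Pv_i)$ has Dirichlet energy at most $C(M)/h$.

*Proof.* We claim that if $0\le v\le1$, $\mathcal E(v)\le M$ and $\mathsf Pv(z)\in[1/3,2/3]$, then
$$\mathsf P[v(1-v)](z)\ge c(M)>0 .$$
By Möbius invariance of Dirichlet energy, we may take $z=0$. If the claim failed, compactness of the embedding $H^{1/2}\subset L^2$ would give a nonconstant indicator $\mathbf1_A$ of finite energy. But
$$\mathcal E(\mathbf1_A)=\int_{-1/2}^{1/2}|A\triangle(A+t)|\,t^{-2}dt=\infty,$$
since subadditivity in $t$ gives $|A\triangle(A+t)|\ge c|t|$. This proves the claim.

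Nestedness gives $\sum_iv_i(1-v_i)\le1/4$. So at each point, at most $1/(4c(M))$ of the gradients $\nabla\chi(\mathsf Pv_i)$ are nonzero. The Cauchy–Schwarz inequality finishes the proof. ∎

**Approximation.** Let $\varphi_{j,n}$ be the piecewise linear interpolation of $\varphi_j$ on the grid of mesh $2^{-n}$. For Lipschitz $u$,
$$\mathcal E(u\circ\varphi_{j,n})\le3\,\mathcal E(u\circ\varphi_j)+C\operatorname{Lip}(u)^2\sum_{|I|=2^{-n}}\mu_j(I)^2.\tag{19}$$
For pairs at distance at most $2^{-n}$, this follows from the slope bound $\operatorname{Lip}(u)2^n\mu_j(3I)$ on $3I$. For the other pairs, use $|u\circ\varphi_{j,n}-u\circ\varphi_j|\le\operatorname{Lip}(u)\mu_j(I)$ on $I$. The last sum in (19) tends to zero because $\mu_j$ has no atoms.

The maps $\varphi_{j,n}$ are bi-Lipschitz. The classical quasisymmetric welding theorem [3] gives weldings $(F_n,f_{1,n},f_{2,n})$ whose curves are quasicircles. Normalise by $f_{1,n}(0)=0$ and $f_{2,n}(z)=z+O(1)$ at infinity. By Koebe's estimates, the curves lie in $\{|z|\le4\}$, and $f_{2,n}(\{|z|\ge2\})$ contains $\{|z|\ge8\}$.

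**Equicontinuity.** Fix a cell $K$ of large level $N$, and take the functions of Proposition 9. On side $j$ of the $n$-th curve, define
$$W=\frac1h\sum_i\chi\big(\mathsf P[u_i\circ\varphi_{j,n}]\big)\circ f_{j,n}^{-1}.$$
The two definitions agree on the curve. Quasicircles are removable for continuous $W^{1,2}$ functions. So by (19) and Lemma 10, for large $n$ the function $W$ is Sobolev on the plane, with energy at most $C/N$.

We have $W=1$ on the continuum $F_n(K)$. For large $N$ and $n$, the support of $u_1\circ\varphi_{2,n}$ has measure less than $1/9$. The exterior Poisson kernel is at most $3$ on $\{|z|\ge2\}$, so $W=0$ on $\{|z|\ge8\}$. The standard lower bound for the capacity of a continuum now gives
$$\frac{c}{\ln(16/\operatorname{diam}F_n(K))}\le\frac CN .$$
Therefore, uniformly over cells $K$ of level $N$,
$$\limsup_{n\to\infty}\operatorname{diam}F_n(K)\le C2^{-cN}.$$

There are finitely many cells at each level, so the sequence $(F_n)$ is equicontinuous. Along a subsequence it converges uniformly to a Hölder map $F$. By the maximum principle, $f_{1,n}$ and $f_{2,n}(z)-z$ converge uniformly on their closed domains. The limits $f_j$ have boundary values $F\circ\varphi_j$.

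By Hurwitz's theorem and the normalisation, $f_2$ is univalent. Hence $F$ is nonconstant, and $f_1$ is univalent too. Their images $\Omega_1,\Omega_2$ are disjoint, and both have boundary $F(\mathbb T)$.

**Injectivity.** Suppose $F(s)=F(t)=z_0$ with $s\ne t$. The image under $f_1$ of the chord joining the two corresponding boundary points is a Jordan curve $\Gamma_0\subset\Omega_1\cup\{z_0\}$. The two parts of the disc map to opposite sides of $\Gamma_0$, while $\Omega_2$ lies outside $\Gamma_0$.

Consider the circular boundary arc of the part mapped inside. Its image lies in both the closed interior of $\Gamma_0$ and $\overline{\Omega_2}$, and it avoids $\Omega_1$. So the image is $\{z_0\}$. Schwarz reflection then makes $f_1$ constant, a contradiction. Thus $F$ is injective and $(F,f_1,f_2)$ is a welding. This proves part 1.

**Regularity and uniqueness.** If $\gamma_j<2$, then $\varphi_j$ is Hölder by (F1). So $f_j$ has Hölder boundary values, and is therefore Hölder up to the circle. This proves part 2.

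At least one parameter is subcritical. Jones and Smirnov [10] proved that the boundary of a simply connected domain with a Hölder Riemann map is conformally removable. Hence $F(\mathbb T)$ is removable. Any second welding differs from ours by a homeomorphism of the sphere that is conformal off this curve, and so by a Möbius map. This proves part 3. ∎
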